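\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}

\title{Monotonicity and partial regularity for stationary intrinsic biharmonic maps in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a monotonicity inequality for stationary critical points of the intrinsic bienergy $\int|\tau(u)|^2$ on five-dimensional domains, with values in an arbitrary closed manifold: if the scale invariant energy is small on a ball, it remains comparably small on every smaller concentric ball. A vanishing theorem and an $\varepsilon$-regularity theorem follow, and such maps are smooth outside a closed set of zero length. The dimension is optimal. In each dimension $n\ge6$ we give examples for which all these conclusions fail.
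\end{abstract}

\section{Introduction}

In 1983, Eells and Lemaire \cite{EL} proposed the study of higher order energies of maps between Riemannian manifolds. The first of these is the intrinsic bienergy $\int|\tau(u)|^2$, where $\tau(u)$ is the tension field. Its Euler--Lagrange equation and its stress-energy tensor were computed by Jiang \cite{J1,J2}. The regularity theory began with the work of Chang, Wang and Yang \cite{CWY} on the extrinsic bienergy $\int|\Delta u|^2$, which depends on an embedding of the target. In dimension four, the critical points of both functionals are smooth \cite{W1,LR}.

In dimension $n\ge5$ one hopes that a stationary critical point is smooth outside a closed set of zero $\mathcal H^{n-4}$ measure. A proof has two parts. One shows first that a weak solution is smooth if its scale invariant energy is small on \emph{all} balls. This is known for both functionals \cite{W2,St,GWX}. One must then deduce smallness on all balls from smallness on \emph{one} ball. For the extrinsic bienergy this is done with the monotonicity formula of \cite{CWY,An}. For the energy $\int|\nabla du|^2$ a corresponding formula is due to Moser \cite{M1}; see also Scheven \cite{Sc}. For $\int|\tau(u)|^2$ the same computation leaves an additional quartic term, which has no sign. Partial regularity is stated in \cite{W2} for this functional too, but as far as we know the second part of the proof has not been carried out for it, for general targets, in any dimension $n\ge5$.

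In this paper we show that the answer depends on the dimension. For $n=5$ put
\[
\E(x,r)=r^{-1}\int_{B(x,r)}|\tau(u)|^2+r^{-3}\int_{B(x,r)}|\nabla u|^2 .
\]
Our main result is that every stationary intrinsic biharmonic map into a closed manifold $N$ satisfies
\[
\E(x,R)\le\varepsilon_0\quad\Longrightarrow\quad \E(x,r)\le C\,\E(x,R)\quad\text{for all }0<r\le R,
\]
where $\varepsilon_0$ and $C$ depend only on $N$ (see Theorem \ref{mono}). No condition is placed on the curvature of $N$ or on its harmonic spheres. We deduce a vanishing theorem on $\R^5$ and smoothness outside a closed $\mathcal H^1$-null set (see Corollary \ref{vanish} and Theorem \ref{reg}). These conclusions fail for $n\ge6$ (see Theorem \ref{sharp}). So they cannot be obtained by an argument which, like the extrinsic one, is independent of the dimension.

The proof uses the conservation law of the stress-energy tensor in two forms. On spheres of small energy the quartic term is absorbed by the Sobolev inequality of $S^4$. Across the remaining spheres we use only that the tensor has positive trace. Each change from one form to the other creates a boundary term, and there may be infinitely many changes. We control the sum of these terms by the Euler--Lagrange equation. This step combines a truncation in the manner of Acerbi and Fusco \cite{AF} with an almost orthogonality argument of Coifman--Meyer type \cite{CM} (see \S4). A pigeonhole argument then finds a threshold between the two kinds of spheres at which the total error can be absorbed.

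\section{The stress-energy tensor and a radial identity}

Let $N\subset\R^L$ be a closed submanifold with second fundamental form $\II$, and let $P(y)$ be the orthogonal projection onto $T_yN$. A map $u\in W^{2,2}(\Omega,N)$, $\Omega\subset\R^n$, is bounded, so $\nabla u\in L^4_{loc}$. Its tension field is
\[
\tau=P(u)\Delta u=\Delta u-\textstyle\sum_i\II(\partial_iu,\partial_iu).
\]
In \S\S2--5, $X\lesssim Y$ means $X\le CY$ with $C$ depending only on $N$. We write $B_r=B(0,r)$, and $\M$ denotes the uncentred Hardy--Littlewood maximal operator.

\begin{definition}
The map $u$ is \emph{weakly biharmonic} if it is critical for $\int|\tau|^2$ under variations in the target, that is,
\begin{equation}\label{EL}
\int\tau\cdot\big\{\Delta(P(u)\zeta)+(D_{P(u)\zeta}P)(u)\,\Delta u\big\}=0,
\qquad \zeta\in C_c^\infty(\Omega,\R^L).
\end{equation}
It is \emph{stationary biharmonic} if it is also critical under variations in the domain, that is,
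\begin{equation}\label{stat}
\int 4\,\tau\cdot\partial_{ij}u\,\partial_iX^j+2\,\tau\cdot\partial_ju\,\Delta X^j-|\tau|^2\dv X=0,
\qquad X\in C_c^\infty(\Omega,\R^n).
\end{equation}
\end{definition}

Here and below, ``biharmonic'' means intrinsic biharmonic. Equation \eqref{stat} says that the stress-energy tensor is divergence free (cf.\ \cite{BE,J2,LMO}). Expanding \eqref{EL} gives
\begin{equation}\label{jac}
\Delta\tau=\dv F+F_0,\qquad |F|\lesssim|\nabla u||\tau|,\qquad
|F_0|\lesssim(|\nabla^2u|+|\nabla u|^2)|\tau|.
\end{equation}

From now until \S6 we take $n=5$. We need one result from the regularity theory of biharmonic maps. It does not involve stationarity.

\begin{lemma}[\cite{W2,St}; see also \cite{GWX}]\label{morrey}
There is $\varepsilon_*(N)>0$ such that a weakly biharmonic map $u\in W^{2,2}(B_1,N)$ is smooth in $B_{1/2}$ whenever
$r^{-1}\int_{B(x,r)\cap B_1}(|\nabla^2u|^2+|\nabla u|^4)\le\varepsilon_*$ for all $x\in B_1$ and $r>0$.
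\end{lemma}

Set
\[
T(x,r)=r^{-1}\int_{B(x,r)}|\tau|^2,\qquad
\Theta(x,r)=r^{-3}\int_{B(x,r)}|\nabla u|^2,\qquad \E=T+\Theta .
\]
We use cylindrical coordinates $x=e^t\theta$, $\theta\in S^4$. A prime denotes $\partial_t$, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(S^4)$. Put $v(t,\theta)=u(e^t\theta)$, $V=v'$, $Dv=(V,\nabla_Sv)$ and $\sigma=e^{2t}\tau$. Define the following functions of $t$:
\begin{gather*}
f=T(0,e^t),\qquad A=\|\sigma\|^2,\qquad g=\|\nabla_Sv\|^2,\qquad k=\|V\|^2,\\
a=\langle\sigma,V\rangle,\qquad b=\langle\Delta_Sv,V\rangle,\qquad d=\|V'\|^2+\|\nabla_SV\|^2+3k .
\end{gather*}

\begin{lemma}\label{radial}
If $u$ is stationary biharmonic in $B_1$, then $a,b,g,k\in W^{1,1}_{loc}(-\infty,0)$ and
\begin{equation}\label{two}
f'=A-f=4(d-E)+R',
\end{equation}
where $|E|\lesssim\int_{S^4}|V|^2|Dv|^2$ and
\begin{equation}\label{R}
R=4b-2a+8k-2g=-(g+k)'-2(g-k).
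\end{equation}
\end{lemma}

\begin{proof}
Since $e^tf=\int_{-\infty}^te^sA\,ds$, we have $f'=A-f$. In \eqref{stat} take $X=\psi(t)x$, where $\psi'\in C_c^\infty(-\infty,0)$ and $\psi(0)=0$. This gives
\[
\int e^t\big\{-\psi A+\psi'\big(4\langle\sigma,V'\rangle+6a-A\big)+2\psi''a\big\}\,dt=0 .
\]
After integration by parts we obtain, in the sense of distributions,
\begin{equation}\label{flux}
A-f=4\langle\sigma,V'\rangle+4a-2a' .
\end{equation}
In particular $a\in W^{1,1}_{loc}$. For every $\R^L$-valued map $v$ of class $W^{2,2}$ we have $g'=-2b$ and $b'=\langle\Delta_Sv,V'\rangle-\|\nabla_SV\|^2$.

Now $\sigma=V'+3V+\Delta_Sv-Q$, where $Q=\operatorname{tr}\II(Dv,Dv)$ is normal to $N$. Hence
\[
a=\tfrac12k'+3k+b,\qquad
\langle\sigma,V'\rangle=\|V'\|^2+\|\nabla_SV\|^2+\tfrac32k'+b'-E,
\]
with $E=\langle Q,V'\rangle=\langle Q,\II(V,V)\rangle$. Substitution in \eqref{flux} proves the lemma.
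\end{proof}

\begin{remark}
Without the term $E$, the identity $(f-R)'=4(d-E)$ has the form of the extrinsic monotonicity formula of \cite{CWY,An}.
\end{remark}

\section{Maps with small tension field}

In this section $u$ is any $N$-valued map of class $W^{2,2}$. Related estimates, under a smallness condition at all scales, are due to Moser \cite{M2}. We have to allow exceptional balls, inside which nothing is known about $\nabla^2u$.

The identity $\dv(|\nabla u|^2I-2\nabla u\otimes\nabla u)=-2\tau\cdot\nabla u$, tested with the position vector, gives $r\partial_r\Theta\ge-2\sqrt{T\Theta}$. Therefore
\begin{equation}\label{harm}
\sqrt{\Theta(x,\rho)}\le\sqrt{\Theta(x,r)}+\int_\rho^r\sqrt{T(x,s)}\,\frac{ds}s,\qquad \rho\le r .
\end{equation}

\begin{lemma}\label{integ}
There is $\delta_0>0$ with the following property. Let $\delta\le\delta_0$, and let $D_i$ be countably many balls of radii $\rho_i$ such that the balls $\frac15D_i$ are disjoint. Suppose that $\int_{2D_i\cap B_1}|\nabla u|^2\le\delta\rho_i^3$, and that $\E(x,r)\le\delta$ for $x\in B_1\setminus\bigcup D_i$ and $r\le1-|x|$. Then for $p\in\{\frac32,2\}$,
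\begin{equation}\label{Lp}
\|\nabla u\|^2_{L^{2p}(B_{1/2}\setminus\bigcup2D_i)}\lesssim
\sqrt\delta\,\|\tau\|_{L^p(B_1)}+\delta\Big(\sum\rho_i^{5-2p}\Big)^{1/p}+\|\nabla u\|_{L^1(B_1)}^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $j\ge0$ let $\Omega_j=B_{1-2^{-j-1}}\setminus\bigcup(1+2^{-j})D_i$ and $s=2^{-j-3}$. For almost every $x\in\Omega_j$,
\[
|\nabla u(x)|\lesssim s^{-5}\int_{B(x,s)}|\nabla u|+\int_{B(x,s)}\frac{|\Delta u(y)|}{|x-y|^4}\,dy .
\]
Let $\M_s$ be the centred maximal operator over radii at most $s$. The mean of $|\Delta u|$ over $B(x,r)$, $r\le s$, is at most $C\sqrt\delta\,r^{-2}$, and also at most $\M_s(\Delta u)(x)$. Summing over dyadic radii, as in \cite{He}, we get
\[
|\nabla u(x)|^2\lesssim2^{10j}\|\nabla u\|_{L^1}^2+\sqrt\delta\,\M_s\big(|\tau|+|\nabla u|^2\big)(x).
\]
If $B(x,r)$ meets $(1+2^{-j-1})D_i$, then $r\ge2^{-j-1}\rho_i$, and so $\frac15D_i\subset B(x,2^{j+3}r)$. It follows that
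\[
\M_s(|\nabla u|^2)(x)\lesssim\M\big(|\nabla u|^21_{\Omega_{j+1}}\big)(x)
+2^{5j}\M\Big(\sum\delta\rho_i^{-2}1_{\frac15D_i}\Big)(x).
\]
Let $Y_j=\|\nabla u\|^2_{L^{2p}(\Omega_j)}$, and let $Y$ be the right side of \eqref{Lp}. The maximal theorem gives $Y_j\le C\sqrt\delta\,Y_{j+1}+C2^{10j}Y$. The $Y_j$ are bounded, since $\nabla u\in L^4(B_1)$. If $C\sqrt{\delta_0}\le2^{-11}$, iteration yields $Y_0\lesssim Y$.
\end{proof}

\begin{lemma}\label{decay}
There is $\delta_1>0$ such that, if $\Theta(x,R)+\sup_{\rho\le r\le R}T(x,r)\le\delta\le\delta_1$, then $\Theta(x,r)\lesssim\delta$ for $\rho\le r\le R$.
\end{lemma}

\begin{proof}
By scaling and iteration, it suffices to find $\vartheta,\eta\in(0,1)$ such that
\begin{equation}\label{dec}
\Theta(0,\vartheta)\le\tfrac12\Theta_1+C\,T(0,1)\qquad\text{whenever }\Theta_1:=\Theta(0,1)\le\eta .
\end{equation}
Taking $C=\vartheta^{-3}\eta^{-1}$, we may assume that $T(0,1)<\eta\Theta_1$.

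For $x\in B_{1/2}$ let $r(x)$ be the supremum of the radii $r\le\frac12$ with $T(x,r)>\Theta_1r$, or $0$ if there are none. Then $r(x)\le\sqrt\eta$. By \eqref{harm}, $\E(x,r)\lesssim\Theta_1$ for $r(x)\le r\le\frac12$. Vitali's lemma gives disjoint balls $B(x_i,r_i)$, $r_i=r(x_i)$, such that the balls $D_i=B(x_i,5r_i)$ cover $\{r(x)>0\}$. Moreover $\sum r_i^2\le T(0,1)/\Theta_1\le\eta$.

Let $\Omega=B_{1/4}\setminus\bigcup2D_i$. Lemma \ref{integ}, applied on $B_{1/2}$ with $p=\frac32$ and $\delta=C\Theta_1$, gives the first of the estimates
\[
\|\nabla u\|_{L^3(\Omega)}^2\lesssim\Theta_1,\qquad
\int_{\bigcup2D_i}|\nabla u|^2\lesssim\Theta_1\sum r_i^3\le\eta\Theta_1 .
\]
Let $w$ be the gradient of the Newtonian potential of $1_{B_1}\Delta u$. Then $\|w\|_{L^1(B_1)}\lesssim\|\Delta u\|_{L^1(B_1)}\lesssim\sqrt{\eta\Theta_1}$. Since $\nabla u-w$ is harmonic, it is bounded by $C\sqrt{\Theta_1}$ in $B_{1/2}$. Interpolation between $L^1$ and $L^3$ gives $\int_\Omega|w|^2\lesssim\eta^{1/4}\Theta_1$. Hence
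\[
\Theta(0,\vartheta)\lesssim(\vartheta^2+\vartheta^{-3}\eta^{1/4})\Theta_1\qquad(\vartheta\le\tfrac14).
\]
Choosing first $\vartheta$ and then $\eta$ proves \eqref{dec}.
\end{proof}

\section{A truncation lemma on the cylinder}

For $j\ge0$, let $P_j$ be the projection onto the spherical harmonics on $S^4$ whose degree $l$ satisfies $2^j\le l+1<2^{j+1}$. Write $y_j=P_jy$. The range of $P_j$ has dimension $O(2^{4j})$, and $H^1(S^4)\subset L^4(S^4)$. By duality,
\begin{equation}\label{bern}
\|P_jF\|\lesssim4^j\|F\|_{L^1},\qquad
\|P_j\dv_SF\|\lesssim4^j\|F\|_{L^{4/3}},\qquad
\|F\|_{H^{-1}}\lesssim\|F\|_{L^{4/3}} .
\end{equation}

\begin{lemma}\label{trunc}
Let $I$ be a bounded interval and $0\le h\in L^1(\R)$. Let $y\in L^2(I\times S^4,\R^L)$ satisfy $y'=p+q$, where $q\in L^1(I,H^{-1})$, $p_j\in W^{1,1}(I,L^2)$ for each $j$, and
\[
\|y\|+\|q\|_{H^{-1}}+\sup_j4^{-j}\|p_j'\|\le h\qquad\text{a.e.\ in }I .
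\]
Let $\lambda>0$, and suppose that the components of $Z=\{\M h>\lambda\}$ have length at most $1$. Let $V\in H^1(I\times S^4,\R^L)$ vanish within distance $10$ of the ends of $I$. Then there is $c\in H^1_0(I)$ such that
\[
c=\langle y,V\rangle\ \text{ a.e.\ in }I\setminus Z,\qquad
|c|\le\lambda\|V\|,\qquad \|c'\|_{L^2(I)}\lesssim\lambda\|V\|_{H^1(I\times S^4)} .
\]
\end{lemma}

\begin{proof}
We work within distance $2$ of the support of $V$, and extend $V$ by zero. Each $y_j$ is absolutely continuous. The mean of $h$ is at most $\lambda$ on every interval whose closure contains a point outside $Z$. Applying this to finite sums of the $y_j$, we see that $\|y(t)\|\le\lambda$ at every $t\notin Z$.

Define $\hat y,\hat p,\hat q$ to be $y,p,q$ outside $Z$. On each component of $Z$, let $\hat y$ be the affine interpolation of $y$, and let $\hat p,\hat q$ be the means of $p,q$. Then
\[
\hat y'=\hat p+\hat q,\qquad \|\hat y\|\le\lambda,\qquad\|\hat q\|_{H^{-1}}\le\lambda .
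\]
Put $\ell=2^j$. We claim that on each interval $K$ of length $1/\ell$,
\begin{equation}\label{var}
\sup_K\|\hat p_j\|+\operatorname{Var}_K\hat p_j\lesssim\ell\lambda .
\end{equation}
On a component of $Z$ of length at least $1/\ell$, the function $\hat p_j=\hat y_j'-\hat q_j$ is a constant of norm $O(\ell\lambda)$. This settles the case $K\subset Z$. Otherwise take $t^*\in K\setminus Z$. On $[t^*-3/\ell,t^*+3/\ell]$ the variation of $p_j$ is at most $\ell^2\int h\le6\ell\lambda$. Testing $p_j=y_j'-q_j$ with a bump function on this interval then gives $\|p_j\|\lesssim\ell\lambda$ there. Replacing a function by its means on subintervals does not increase its variation, and $K$ meets at most two components of length at least $1/\ell$. This proves \eqref{var}.

Let $c_j=\langle\hat y_j,V_j\rangle$ and $c=\sum c_j$. Only the bound on $c'$ remains to be shown. We have $c_j'=s_j+r_j$, where
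\[
s_j=\langle\hat p_j,V_j\rangle,\qquad r_j=\langle\hat y_j,V_j'\rangle+\langle\hat q_j,V_j\rangle .
\]
Set $n_j^2=\int(\|V_j'\|^2+\ell^2\|V_j\|^2)\,dt$, so that $\sum n_j^2\lesssim\|V\|_{H^1}^2$. Then
\[
\|r_j\|_{L^2}+\|s_j\|_{L^2}+\ell\|c_j\|_{L^2}\lesssim\lambda n_j,\qquad
\Big\|\sum|r_j|\Big\|_{L^2}\lesssim\lambda\|V\|_{H^1},
\]
the second bound by the Cauchy--Schwarz inequality in $j$.

Let $\phi_j=\ell\,1_{[0,1/\ell]}$ and $\psi_j=(1-\ell t)1_{[0,1/\ell]}$, so that $\psi_j'=\delta_{t=0}-\phi_j$. For $w\in L^2(\R)$ we have $\int|w|\sum|r_j|*\phi_j\le\int\M w\sum|r_j|$. Hence $\sum|r_j|*\phi_j$ also has $L^2$ norm $O(\lambda\|V\|_{H^1})$. It is therefore enough to sum the functions
\[
w_j=s_j+r_j*\phi_j=(c_j-r_j*\psi_j)' .
\]
These two expressions give $\|w_j\|_{L^2}+\ell\|w_j\|_{\dot H^{-1}}\lesssim\lambda n_j$.

Let $|\alpha|\le1/\ell$. On each interval $K$ of length $1/\ell$, \eqref{var} and the one-dimensional Sobolev inequality give
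\[
\int_K\|\hat p_j(t+\alpha)-\hat p_j(t)\|^2dt\lesssim\ell^2\lambda^2|\alpha|,\qquad
\sup_K\|V_j\|^2\lesssim\frac1\ell\int_K(\|V_j'\|^2+\ell^2\|V_j\|^2).
\]
Also $\int\|V_j(t+\alpha)-V_j(t)\|^2dt\le\alpha^2n_j^2$ and $\|\phi_j(\cdot+\alpha)-\phi_j\|_{L^1}\le2\ell|\alpha|$. Consequently
\[
\|w_j(\cdot+\alpha)-w_j\|_{L^2}\lesssim\lambda n_j(\ell|\alpha|)^{1/2}.
\]
It follows that $\|w_j\|_{\dot H^{\pm1/4}}\lesssim2^{\pm j/4}\lambda n_j$. Thus $|\int w_iw_j|\lesssim2^{-|i-j|/4}\lambda^2n_in_j$, and so $\|\sum w_j\|_{L^2}\lesssim\lambda\|V\|_{H^1}$.
\end{proof}

\section{Monotonicity, vanishing and partial regularity}

\begin{proposition}\label{main}
There is $\varepsilon>0$ with the following property. Let $u\in W^{2,2}(B_1,N)$ be stationary biharmonic, let $0<\rho<1$, and suppose that $\mu:=\sup_{\rho\le s\le1}\E(0,s)\le\varepsilon$. Then
\begin{equation}\label{prop}
T(0,r)\lesssim\E(0,1)+(\rho/r)^{3/2}\mu\qquad\text{for }\rho\le r\le1 .
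\end{equation}
\end{proposition}

\begin{proof}
We may assume that $e^{30}\rho\le r\le e^{-30}$. We shall choose constants $\delta,\lambda_0,\eta,K,\varepsilon$, in this order, depending only on $N$. Implicit constants do not depend on the last four. Let $I=(\log\rho+1,-3)$, and let $I_\partial$ be the part of $I$ within distance $12$ of its ends.

\medskip\noindent\emph{Step 1. Cutting out the balls of large bienergy.}
Let $\mathcal A=\{\rho<|x|<\frac12\}$. For $x\in\mathcal A$ we have $\E(x,|x|)\le8\varepsilon$. Let $r(x)$ be the supremum of the radii $s\le|x|$ with $T(x,s)>\delta$, or $0$ if there are none. Then $r(x)\le2\varepsilon|x|/\delta$. By Lemma \ref{decay},
\begin{equation}\label{good}
\E(x,s)\le C\delta\qquad\text{for }r(x)\le s\le|x|,
\end{equation}
with $C$ independent of $\delta$. Fix $\delta$ so small that Lemma \ref{decay} applies here and that $8C\delta\le\delta_0$.

Choose disjoint balls $B(x_i,r_i)$, $r_i=r(x_i)$, such that the balls $D_i=B(x_i,5r_i)$ cover $\{r(x)>0\}$. Note that $\int_{B(x_i,r_i)}|\tau|^2=\delta r_i$. Take standard cutoff functions $\zeta_i$, equal to $1$ on $2D_i$ and supported in $3D_i$. Put
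\[
\varphi=\prod(1-\zeta_i),\qquad\omega=\sum r_i^{-1}1_{3D_i},\qquad
\Omega=\mathcal A\setminus\bigcup2D_i,\qquad W=\varphi\nabla u .
\]
By Bojarski's lemma \cite{Bo}, which is the dual form of the maximal theorem, $\int\omega^4\lesssim\sum r_i$. The same holds for every subfamily of the balls. Thus $\varphi\in W^{2,2}\cap W^{1,4}$, with $|\nabla\varphi|\lesssim\omega1_\Omega$ and $|\nabla^2\varphi|\lesssim\omega^2$ in $\mathcal A$. Define the truncated energy density
\[
\mathfrak e=|\tau|^2+\omega^4+1_\Omega|\nabla u|^4+|\nabla W|^2+|x|^{-2}|W|^2 .
\]
It also controls $\varphi^2|\nabla^2u|^2$.

Let $B=B(x,s)$ be a ball such that
\begin{equation}\label{adm}
8B\subset\mathcal A,\qquad T(x,s')\le\delta/100\quad\text{for }s\le s'\le|x| .
\end{equation}
We claim that
\begin{equation}\label{local}
\begin{split}
\int_B\mathfrak e\lesssim{}&\int_{8B}\big(|\tau|^2+|x|^{-2}|W|^2\big)+s^{-15}\Big(\int_{4B}|W|\Big)^4\\
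&+\min\Big\{s^{-5}\Big(\int_{2B}|\nabla W|\Big)^2,\ s^{-2}\int_{2B}|W|^2\Big\}.
\end{split}
\end{equation}
Consider only those $i$ for which $3D_i$ meets $4B$. If $r_i\ge s/10$, then $B(x_i,r_i)\subset B(x,56r_i)$, contrary to \eqref{adm}. So $r_i<s/10$, and
\[
\sum r_i\le\delta^{-1}\int_{8B}|\tau|^2\le s.
\]
By \eqref{good}, $\int_{4B}(1-\varphi)|\nabla u|\lesssim\sum r_i^4\le s^3\sum r_i$. Lemma \ref{integ} on $4B$, with $p=2$, now gives
\[
\int_{2B}\big(\omega^4+1_\Omega|\nabla u|^4\big)\lesssim\int_{8B}|\tau|^2+s^{-15}\Big(\int_{4B}|W|\Big)^4 .
\]
The divergence and the curl of $W$ are bounded by $C(|\tau|+1_\Omega|\nabla u|^2+\omega^2)$. So \eqref{local} follows from the interior estimate for the div--curl system.

\medskip\noindent\emph{Step 2. The energy on spheres.}
For $t\in I$ define
\[
\mathsf e(t)=e^{4t}\int_{S^4}\mathfrak e(e^t\theta)\,d\theta,\qquad h=\sqrt{\mathsf e}+\mathsf e,
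\]
and extend both by zero. Let $\tilde V=\varphi V$ and $U=\varphi\nabla_Sv$. Define $\tilde g,\tilde k,\tilde d$ as in \S2, with $U,\tilde V$ in place of $\nabla_Sv,V$. Then
\[
A+\tilde d+\|U\|_{H^1(S^4)}^2+\|U'\|^2\lesssim\mathsf e .
\]
Apply \eqref{local} with $s=|x|/100$, using the second entry of the minimum. We obtain
\begin{equation}\label{unit}
\int_t^{t+1}\mathsf e\lesssim\E(0,e^{t+2})\le\varepsilon,\qquad f+\tilde g+\tilde k\lesssim\varepsilon\qquad(t\in I).
\end{equation}
The bound on $\tilde g+\tilde k$ follows from the first bound, since this function and its derivative are $O(\mathsf e)$.

Let $\lambda=\lambda_j=2^{-j}\lambda_0$ with $0\le j\le K$, and let $Z=Z_j=\{\M h>\lambda\}$. Each component $J$ of $Z$ satisfies
\begin{equation}\label{comp}
\tfrac12\lambda|J|\le\int_Jh\le\lambda|J| .
\end{equation}
We shall have $\sqrt\varepsilon\ll\lambda_K$, so \eqref{unit} and \eqref{comp} imply $|J|\le1$. Almost everywhere outside $Z$ we have $\mathsf e\le\lambda^2$.

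Let $G$ be the set of points of $I\setminus Z$ at distance at least $1$ from the ends of $I$. Suppose that the sphere $|x|=e^t$ meets $3D_i$. Then the mean of $A$ over an interval of length $Cr_i/|x_i|$ about $t$ is at least $\delta/C$. Hence, if $\lambda_0$ is small, the spheres with $t\in G$ meet no $3D_i$. So the truncated quantities agree with the original ones almost everywhere on $G$.

On $G$ the Sobolev inequality gives $\|Dv\|_{L^4(S^4)}^2\lesssim\mathsf e$ and $\|V\|_{L^4(S^4)}^2\lesssim d$. Therefore $|E|\lesssim\lambda^2d$. The equation $\Delta_Sv=\sigma-V'-3V+Q$ gives $\mathsf e\lesssim A+d+\mathsf e^2$ there. For small $\lambda_0$ we conclude that
\begin{equation}\label{onG}
4|E|\le d,\qquad \mathsf e\lesssim A+d\qquad\text{a.e.\ on }G .
\end{equation}

Put $t_0=\log r+1$, $\varpi(t)=\min\{1,e^{3(t-t_0)/2}\}$ and $dm=\varpi\,dt$. The weight $\varpi$ varies by a bounded factor on unit intervals. Define
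\begin{gather*}
\mathcal B=\int_{I_\partial}(\mathsf e+f)\,dm,\qquad \nu=\int_I\tilde d\,dm,\qquad
m_j=\int_{Z_j}\mathsf e\,dm,\qquad \mathcal D_j=\lambda_j^2\,m(Z_j),\\
\Gamma_j=\int_{I\cap Z_j}A\,dm+\int_{I\setminus Z_j}\tilde d\,dm+\mathcal B .
\end{gather*}
All these quantities are finite. By \eqref{unit}, $\mathcal B$ is bounded by a multiple of the right side of \eqref{prop}.

\medskip\noindent\emph{Step 3. Joining the two forms of the conservation law.}
Set $y=4\dv_SU-2\varphi\sigma$, so that $\langle y,\tilde V\rangle=4b-2a$ on $G$. We check that $y/C$ satisfies the hypothesis of Lemma \ref{trunc}. For $\dv_SU$ we take $p=0$ and $q=\dv_SU'$.

For $y_*=\varphi\sigma$ we use \eqref{jac}, which gives
\[
\Delta(\varphi\tau)=\dv(\varphi F+2\tau\nabla\varphi)+(\varphi F_0-F\cdot\nabla\varphi-\tau\Delta\varphi).
\]
The two expressions in parentheses on the right are $O(\mathfrak e^{3/4})$ and $O(\mathfrak e)$. Multiply them by $e^{3t}$ and $e^{4t}$ respectively, and call the results $(H^r,H^S)$ and $H_0$. The equation becomes
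\[
y_*''-y_*'-2y_*+\Delta_Sy_*=(H^r)'+H^r+\dv_SH^S+H_0,
\]
where $\|(H^r,H^S)\|_{L^{4/3}(S^4)}\lesssim\mathsf e^{3/4}\le h$ and $\|H_0\|_{L^1(S^4)}\lesssim h$. By \eqref{bern} we may take $q=y_*+H^r$ and $p=y_*'-q$.

Let $\kappa$ be a cutoff function which vanishes within distance $10$ of the ends of $I$ and equals $1$ at distance at least $11$ from them. Put $\xi=\kappa\sqrt\varpi$ and $\chi=\xi^2$. Apply Lemma \ref{trunc} to $\xi\tilde V$. We get $c\in H_0^1(I)$ with $c=\xi(4b-2a)$ on $G$, $|c|\lesssim\lambda\sqrt{\varepsilon\varpi}$ and $\|c'\|_{L^2}\lesssim\lambda\sqrt\nu$.

The function $\mathcal R=\xi c+\chi(8\tilde k-2\tilde g)$ is absolutely continuous, has compact support, and equals $\chi R$ almost everywhere on $G$. Hence $\mathcal R'=(\chi R)'$ almost everywhere on $G$, and
\[
\int_G(\chi R)'=-\int_Z\mathcal R'.
\]
By \eqref{unit} we have $|\tilde g'|+|\tilde k'|\lesssim\sqrt{\varepsilon\mathsf e}$. By \eqref{comp} we have $\int_Z\sqrt{\mathsf e}\,dm\lesssim\lambda m(Z)$. Therefore
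\begin{equation}\label{jump}
\Big|\int_G(\chi R)'\Big|\lesssim\sqrt{\mathcal D_j\nu}+\sqrt\varepsilon\,\lambda\, m(Z).
\end{equation}

Now use the first form of \eqref{two} on $Z$ and the second on $G$:
\[
0=\int\chi'f+\int_Z\chi(A-f)+4\int_G\chi(d-E)+\int_G(\chi R)'-\int_G\chi'R .
\]
In the last integral, $-R=(\tilde g+\tilde k)'+2(\tilde g-\tilde k)$ by \eqref{R}. By \eqref{onG}, $4(d-E)\ge\tilde d+6\tilde k$ on $G$. Define
\[
\Lambda=\int\chi'\big\{f+(\tilde g+\tilde k)'+2(\tilde g-\tilde k)\big\}+6\int\chi\tilde k .
\]
This number does not depend on $j$. The integrals over $I\cap Z$ of $f,\tilde g,\tilde k,|\tilde g'|,|\tilde k'|$ against $dm$ are $O(\sqrt\varepsilon\lambda m(Z))$. Replacing $\chi$ by $\varpi$ in the terms containing $A$ and $\tilde d$ costs $O(\mathcal B)$. With \eqref{jump} we arrive at
\begin{equation}\label{basic}
\Lambda+\Gamma_j\le C\big(\sqrt{\mathcal D_j\nu}+\sqrt\varepsilon\,\lambda_K^{-1}\mathcal D_j+\mathcal B\big),
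\qquad0\le j\le K .
\end{equation}

\medskip\noindent\emph{Step 4. The choice of the level.}
We claim that, for some $C_1=C_1(N)\ge1$,
\begin{align}
\textstyle\sum_{i\le j}\mathcal D_i&\le C_1m_j,\label{F1}\\
m_j&\le C_1(\Gamma_j+\mathcal D_j),\label{F2}\\
\nu&\le\Gamma_j+C_1m_j,\label{F3}\\
m_j&\le C_1(\Gamma_j+m_0+\nu).\label{F4}
\end{align}
Inequality \eqref{F3} holds because $\tilde d\lesssim\mathsf e$. Inequality \eqref{F4} follows from \eqref{onG} at the level $\lambda_0$.

For \eqref{F1}, let $S=\sum_{i\le j}\mathcal D_i$ and $H=\sum_{i\le j}\lambda_i1_{Z_i}$. Then $H\le2\lambda_0\le2$ and $\int H^2dm\lesssim S$. By \eqref{comp}, $S\lesssim\int_{Z_j}hH\,dm\lesssim\sqrt{m_jS}+m_j$. This gives \eqref{F1}.

For \eqref{F2}, take a Whitney decomposition of $Z_j$ into intervals $J$ whose dilates $J^*=100J$ lie in $Z_j$ and have bounded overlap. The mean of $h$ over any interval containing $J$ is $O(\lambda_j)$. The intervals which do not meet $I\setminus I_\partial$ contribute at most $\mathcal B$ to $m_j$.

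For any other $J$, rescale so that the shell $\{\log|x|\in J\}$ has radius about $1$. Cover it by balls $B$, centred in the shell, of radius $s\approx|J|$ and such that the balls $8B$ have bounded overlap and lie in the shell over $J^*$. These balls satisfy \eqref{adm} if $\lambda_0$ is small: for $s\le s'\le|x|/2$, the number $T(x,s')$ is bounded by a multiple of a mean of $h$, and for larger $s'$ it is $O(\varepsilon)$. By H\"older's inequality on each sphere and Minkowski's inequality,
\begin{gather*}
\sum_Bs^{-5}\Big(\int_{2B}|\nabla W|\Big)^2\lesssim s^{-1}\Big(\int_{J^*}\|\nabla W\|_{L^2(S^4)}dt\Big)^2\lesssim|J|\lambda_j^2,\\
\sum_Bs^{-15}\Big(\int_{4B}|W|\Big)^4\lesssim s^{-3}\Big(\int_{J^*}\|W\|_{L^4(S^4)}dt\Big)^4\lesssim|J|\lambda_j^4 .
\end{gather*}
Also $\tilde g+\tilde k\lesssim\varepsilon\le\lambda_j^2$. Summing \eqref{local} over the balls gives $\int_J\mathsf e\lesssim\int_{J^*}A+|J|\lambda_j^2$. Summing over $J$ gives \eqref{F2}.

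Let $0<\eta\le1/(2C_1)$ and $K\ge2C_1\eta^{-3}$. We show that some $j\le K$ satisfies
\begin{equation}\label{level}
\mathcal D_j\lesssim\Gamma_j,\qquad\mathcal D_j\nu\lesssim\eta\,\Gamma_j^2 .
\end{equation}

(i) Suppose that $\mathcal D_j\le\eta m_j$ for some $j$. Then $m_j\lesssim\Gamma_j$ by \eqref{F2}, and $\nu\lesssim\Gamma_j$ by \eqref{F3}. So this $j$ will do.

(ii) Suppose that $m_0\le\eta\nu$. Then $\nu\le2\Gamma_0$ by \eqref{F3}, and $\mathcal D_0\lesssim\eta\Gamma_0$ by \eqref{F1}. So $j=0$ will do.

(iii) In the remaining case, $K\eta m_0\le\sum_{i\le K}\mathcal D_i\le C_1m_K$. Hence $m_0+\nu\le2m_0/\eta\le\eta m_K$. Now \eqref{F4} gives $m_K\lesssim\Gamma_K$. So $\mathcal D_K\lesssim\Gamma_K$ and $\nu\lesssim\eta\Gamma_K$, and $j=K$ will do.

Insert \eqref{level} in \eqref{basic}. Choose $\eta$ small, then $K$, and then $\varepsilon$ small. The terms containing $\mathcal D_j$ are absorbed by $\Gamma_j$, and we get
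\begin{equation}\label{Lam}
\Lambda\le C\mathcal B .
\end{equation}

\medskip\noindent\emph{Step 5. Conclusion.}
Outside $I_\partial$ we have $\chi'=\frac32\chi1_{\{t<t_0\}}$ and, as measures, $\chi''\le\frac94\chi1_{\{t<t_0\}}$. Integration by parts gives
\[
\Lambda\ge\int_{\{t<t_0\}\setminus I_\partial}\chi\Big\{\tfrac32f+\big(3-\tfrac94\big)\tilde g+\big(6-3-\tfrac94\big)\tilde k\Big\}-C\mathcal B .
\]
All three coefficients are positive, so \eqref{Lam} implies $\int_{t_0-1}^{t_0}f\lesssim\mathcal B$. Since $e^tf$ is nondecreasing, $T(0,r)=f(t_0-1)\lesssim\mathcal B$. This proves \eqref{prop}.
\end{proof}

\begin{theorem}\label{mono}
For every closed Riemannian manifold $N$ there are $\varepsilon_0,C>0$ with the following property. Let $B(x,R)\subset\R^5$, and let $u\in W^{2,2}(B(x,R),N)$ be a stationary biharmonic map with $\E(x,R)\le\varepsilon_0$. Then
\[
\E(x,r)\le C\,\E(x,R)\qquad\text{for all }0<r\le R .
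\]
\end{theorem}

\begin{proof}
We may take $x=0$, $R=1$ and $\E_1=\E(0,1)>0$. Let $C_*,L_*>1$ be constants to be chosen. Suppose that $T(0,r)=C_*\E_1$ for some $r$, and take the largest such $r$. Put $\rho=r/L_*$. Then $T(0,s)\le L_*C_*\E_1$ on $[\rho,1]$.

If $\varepsilon_0$ is small in terms of $L_*$ and $C_*$, Lemma \ref{decay} gives $\mu\lesssim L_*C_*\E_1$, and Proposition \ref{main} applies. It yields
\[
C_*\E_1\le C\E_1+CL_*^{-1/2}C_*\E_1,
\]
with $C$ independent of $C_*$ and $L_*$. This is impossible if both are large. So $T(0,r)<C_*\E_1$ for all $r$. Lemma \ref{decay} then gives $\Theta(0,r)\lesssim\E_1$.
\end{proof}

Letting $R\to\infty$ we obtain a vanishing theorem.

\begin{corollary}\label{vanish}
A stationary biharmonic map $u\in W^{2,2}_{loc}(\R^5,N)$ with $\liminf_{R\to\infty}\E(0,R)=0$ is constant.
\end{corollary}

\begin{theorem}\label{reg}
Let $\Omega\subset\R^5$ be open, let $N$ be a closed Riemannian manifold, and let $u\in W^{2,2}(\Omega,N)$ be a stationary biharmonic map. There is $\varepsilon_1(N)>0$ such that $u$ is smooth in $B(x,R/4)$ whenever $B(x,R)\subset\Omega$ and $\E(x,R)\le\varepsilon_1$. In particular, $u$ is smooth outside a relatively closed set $\Sigma$ with $\mathcal H^1(\Sigma)=0$.
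\end{theorem}

\begin{proof}
Take $x=0$ and $R=1$. By Theorem \ref{mono}, $\E(y,r)\lesssim\varepsilon_1$ for all $y\in B_{3/4}$ and $r\le\frac14$. Apply Lemma \ref{integ} with no exceptional balls, and then the $L^2$ estimate for the Laplacian. We get
\[
r^{-1}\int_{B(y,r)}(|\nabla u|^4+|\nabla^2u|^2)\lesssim\varepsilon_1\qquad(y\in B_{1/2},\ r\le\tfrac1{16}).
\]
So $u$ is smooth in $B_{1/4}$ by Lemma \ref{morrey}.

For any locally integrable function $w$, $r^{-1}\int_{B(x,r)}|w|\to0$ as $r\to0$ at $\mathcal H^1$-almost every $x$. We apply this to $w=|\tau|^2+|\nabla u|^4$. Since $\Theta(x,r)^2\lesssim r^{-1}\int_{B(x,r)}|\nabla u|^4$, we have $\E(x,r)\to0$ at $\mathcal H^1$-almost every $x$. This proves the second assertion.
\end{proof}

\section{Examples in dimensions $n\ge6$}

\begin{theorem}\label{sharp}
Let $n\ge6$.

(i) There are a closed Riemannian manifold $N_0$ and a nonconstant smooth biharmonic map $u:\R^n\to N_0$ with
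\[
\int_{B_R}(|\nabla^2u|^2+|\nabla u|^4+|\nabla u|^2)=O(R)\qquad\text{as }R\to\infty .
\]

(ii) There are a closed Riemannian manifold $N$ and a stationary biharmonic map in $W^{2,2}(\mathbb T^n,N)$ which is essentially discontinuous at every point of a set of positive Lebesgue measure.
\end{theorem}

Here $\mathbb T=\R/2\pi\mathbb Z$. The scale invariant energy of the map in (i) tends to zero at infinity. So (i) rules out the analogues of Theorem \ref{mono} and Corollary \ref{vanish}, and (ii) rules out the analogue of Theorem \ref{reg}.

We choose the maps first and then adapt the metric of the target. For hypersurfaces this device was used by Koiso and Urakawa \cite{KU}. A smooth map is biharmonic when
\[
\tau_2=\textstyle\sum_i\big(\nabla_i\nabla_i\tau+R^N(\tau,\partial_iu)\partial_iu\big)
\]
vanishes. Put $\alpha_j=\langle\tau,\partial_ju\rangle$ and $B_{ij}=\langle\tau,\nabla_i\partial_ju\rangle$, where the brackets now denote the metric of the target. The conservation law of \cite{J2,LMO} reads
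\begin{equation}\label{cons}
\langle\tau_2,du\rangle=\Delta\alpha+\dv\big(\tfrac12|\tau|^2I-2B\big).
\end{equation}
Write the points of $\R^{n-1}\times\mathbb T$ as $(x,z)$, and let $r=|x|$. Let $Y=\{r_1\le r\le r_2\}$ with $0<r_1<r_2$.

\begin{lemma}\label{adapt}
Let $u$ embed a neighbourhood of $Y$ in $(N,\mathsf h)$, and suppose that the normal part $\tau^\perp$ of $\tau$ vanishes nowhere. Suppose also that $\tau_2$ is supported in $Y$ and that $\langle\tau_2,du\rangle=F(r)\,dr$. Then $u$ is biharmonic for a metric which agrees with $\mathsf h$ outside any given neighbourhood of $u(Y)$. If such embeddings converge smoothly to a biharmonic one with $\tau^\perp\ne0$, the new metrics can be chosen to converge smoothly to $\mathsf h$.
\end{lemma}

\begin{proof}
Write $\tau^\perp=t\nu$ with $t>0$ and $|\nu|=1$. Work in a thin tubular neighbourhood of the image, with projection $\pi$. Let $\vartheta$ be a cutoff function in the normal directions, equal to $1$ near the image. For a normal field $w$, let $l_w$ be the fibrewise linear function $\langle w,\cdot\rangle$.

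The tensor
\[
S=\frac{rF}{n-1}\big(|dx|^2-dr^2\big)-\frac{n-2}{n-1}\,rF\,dz^2
\]
is trace free and has divergence $-\frac{n-2}{n-1}F\,dr$. Hence $S_1=\frac{n-1}{n-2}S$ is trace free and $\dv S_1=-F\,dr$. Put $\mathsf h_1=\mathsf h+\vartheta\,l_\nu\,\pi^*(S_1/t)$. This is a metric if $\vartheta$ has thin support, and it equals $\mathsf h$ along the image. The formula for the Christoffel symbols shows that $\nabla du$ changes by $-S_1\otimes\nu/(2t)$. So $\tau$ and $\alpha$ are unchanged, while $B$ changes by $-S_1/2$. By \eqref{cons}, the new bitension field is normal. It is supported in $Y$, and we write it as $|du|^2w$.

Now put $\mathsf h_2=e^{2q}\mathsf h_1$, where $q=\vartheta\,t^{-1}\big(l_\nu l_w-\frac12\langle\nu,w\rangle l_\nu^2\big)$. Along the image, $q$ and $dq$ vanish, and $\operatorname{Hess}q$ annihilates tangent vectors and sends $\tau$ to $w$. Thus the connection along $u$ is unchanged, and $\sum R^N(\tau,\partial_iu)\partial_iu$ changes by $-|du|^2w$. Hence $\tau_2=0$ for $\mathsf h_2$.

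In the situation of the last assertion, $S_1$ and $w$ tend to zero smoothly, and the width of $\vartheta$ can be kept fixed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) Let $G_1$ and $G_2$ be positive radial solutions of $\Delta G=G$ on $\R^{n-1}\setminus\{0\}$, chosen as follows. The function $G_1$ is smooth at $0$ and increases from $1$ to $\infty$. The function $G_2$ decreases from $\infty$ to $0$, and it decays exponentially with all its derivatives. The functions $p_i=1/G_i$ satisfy
\[
\Delta p_i+p_i=2|\nabla G_i|^2/G_i^3>0\qquad(r>0).
\]
Let $\beta$ be smooth and convex, with $\beta(s)=0$ for $s\le-\frac12$ and $\beta(s)=s$ for $s\ge\frac12$. Then $0\le\beta'\le1$ and $\beta(s)\ge s\beta'(s)$. The function $p=p_1+\beta(p_2-p_1)$ equals $p_1$ near $0$ and $p_2$ near infinity. For $r>0$ it satisfies
\[
\Delta p+p\ge(1-\beta')(\Delta p_1+p_1)+\beta'(\Delta p_2+p_2)>0 .
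\]
Put $G=1/p$ and
\[
u(x,z)=G(x)\,e^{iz}\,(1,x)\in\C^n .
\]
This is a bounded embedding of $\R^{n-1}\times\mathbb T$ in $\C^n\setminus\{0\}$. It tends to zero exponentially as $r\to\infty$, with all its derivatives.

For the Euclidean metric, $\tau=e^{iz}\{(\Delta G-G)(1,x)+2(0,\nabla G)\}$. So $\tau_2=\Delta\tau$ vanishes for small and for large $r$. Modulo tangent vectors,
\[
\tau\equiv-G^2(\Delta p+p)\,e^{iz}(1,x),
\]
and $e^{iz}(1,x)$ is not tangent. Thus $\tau^\perp\ne0$ for $r>0$. The form $\langle\tau_2,du\rangle$ is invariant under $O(n-1)$ and under the isometries of $\mathbb T$. So it has the form $F(r)\,dr$.

By Lemma \ref{adapt}, $u$ is biharmonic for a metric on $\C^n$ which is Euclidean near $0$ and outside a compact set. Dividing by a large lattice gives $N_0$. The lift of $u$ to $\R^n$ proves (i).

(ii) Let $\gamma$ be a circle of radius $1$, parametrized by arc length, on the sphere $S^2$ of radius $\sqrt2$. Its squared geodesic curvature equals the Gauss curvature, so $\gamma$ is biharmonic. Hence $u_1(x,z)=(x,\gamma(z))$ is a biharmonic embedding of $\mathbb T^n$ in $N_1=\mathbb T^{n-1}\times S^2$, with $\tau^\perp\ne0$. Let $\mathsf h_0$ be the product metric on $N_1\times N_0$.

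Choose open balls $D_j\subset\mathbb T^{n-1}$, with centres $a_j$ and disjoint closures, whose union is dense and has a complement $\Sigma_0$ of positive measure. Let $\chi_j$ be a radial cutoff function supported in $D_j$ and equal to $1$ on $\frac12D_j$. For a large integer $l_j$, set
\[
\zeta_j(x,z)=\chi_j(x)\,u\big(l_j(x-a_j),l_jz\big).
\]
The map $(u_1,\zeta_j)$ is biharmonic except over the annulus where $\chi_j$ varies. Near that annulus it tends smoothly to $(u_1,0)$ as $l_j\to\infty$, and it has the symmetry required in Lemma \ref{adapt}. So it is biharmonic for a metric $\mathsf h_0+\mathsf k_j$. Here $\mathsf k_j$ is supported where the $\mathbb T^{n-1}$ coordinate lies in $D_j$, and $\mathsf k_j\to0$ smoothly as $l_j\to\infty$. Moreover
\[
\|\zeta_j\|_{W^{2,2}}^2+\|\nabla\zeta_j\|_{L^4}^4=O(l_j^{5-n}),
\]
which tends to zero because $n\ge6$.

Let $0\le\psi\le1$ be smooth, equal to $1$ on $[-2,2]$ and supported in $(-3,3)$. On $N=N_1\times N_0\times\mathbb T$, with last coordinate $s\in[-\pi,\pi]$, take the metric
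\[
\mathsf h_0+\sum_{j\ge1}\psi(4^js)\,\mathsf k_j+ds^2 .
\]
If the $l_j$ grow fast enough, this metric is smooth and $\sum\zeta_j$ converges in $W^{2,2}\cap W^{1,4}$. Near $s=4^{-J}$ the metric equals $\mathsf h_0+\sum_{j\le J}\mathsf k_j+ds^2$. So the maps $(u_1,\sum_{j\le J}\zeta_j,4^{-J})$ are smooth and biharmonic. They converge in $W^{2,2}\cap W^{1,4}$ to $(u_1,\sum\zeta_j,0)$. Both \eqref{EL} and \eqref{stat} pass to this limit.

Every neighbourhood of a point of $\Sigma_0$ contains some $D_j$. We have $|\zeta_j|=1$ on $\{a_j\}\times\mathbb T$ and $\zeta_j=0$ near $\partial D_j\times\mathbb T$. The limit map is therefore essentially discontinuous at every point of $\Sigma_0\times\mathbb T$.
\end{proof}

\begin{remark}
(1) By Theorem \ref{sharp}, the partial regularity statement of \cite{W2} cannot hold for the intrinsic bienergy and all targets when $n\ge6$. The extrinsic theorem of that paper and Lemma \ref{morrey} are not affected. (2) The dimension is decisive in \eqref{bern} and \eqref{onG}. Both use that the spheres have dimension four, which is the critical dimension of the bienergy.
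\end{remark}

\end{document}
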